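\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Second derivatives for the singular $p$-Laplace equation]{Continuity of second derivatives for the singular $p$-Laplace equation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $p$-harmonic functions belong to $C^{2,\alpha}_\loc$ in every dimension when $3/2\le p<2$, and that their Hessian vanishes at critical points. The proof rests on a Liouville theorem for entire solutions with bounded Hessian, which we obtain from a two-point maximum principle. As a corollary, for the same $p$ and all $\gamma\ge0$, viscosity solutions of $u_t=|Du|^\gamma\Delta_p^Nu$ satisfy $D(|Du|^\gamma Du)\in L^\infty_\loc$. The power $\gamma$ is optimal.
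\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Second order Sobolev estimates for equations of $p$-Laplace type have been obtained in recent years by H{\o}eg and Lindqvist \cite{HL}, by Dong, Peng, Zhang and Zhou \cite{DPZZ}, and by Feng, Parviainen and Sarsa \cite{FPS,FPS2}. The last two papers treat the family
\begin{equation}\label{eq:par}
u_t=|Du|^\gamma\Delta_p^Nu,\qquad
\Delta_p^Nu:=\Delta u+(p-2)\frac{\la D^2uDu,Du\ra}{|Du|^2},
\end{equation}
where $1<p<\infty$ and $\gamma>-1$. For suitable parameters they place $D(|Du|^{\frac{p-2+s}2}Du)$ in $L^2_\loc$. Here we ask when second derivatives are bounded or continuous.

The main obstacle is already present for the stationary solutions of \eqref{eq:par}, the $p$-harmonic functions. They are analytic away from their critical set. In the plane the critical points are isolated, and complex methods show that solutions are $C^2$ when $p<2$ \cite{IM}. In higher dimensions these methods are unavailable, and little is known about the critical set. Our main result extends the planar conclusion to all dimensions, for a range of $p$ that does not depend on the dimension.

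\begin{theorem}\label{thm:main}
Let $n\ge2$ and $3/2\le p<2$. There are $\alpha\in(0,1)$ and $C$, depending only on $n$ and $p$, such that every bounded $p$-harmonic function in $B_1\subset\R^n$ is of class $C^2$ and
\[
\|u\|_{C^{2,\alpha}(B_{1/2})}\le C\|u\|_{L^\infty(B_1)}.
\]
Moreover, $D^2u=0$ wherever $Du=0$.
\end{theorem}

We deduce it from a rigidity statement which is false for harmonic functions.

\begin{theorem}\label{thm:liouville}
Let $n\ge2$ and $3/2\le p<2$. If $u$ is $p$-harmonic in $\R^n$ and $Du$ is globally Lipschitz, then $u$ is affine.
\end{theorem}

For the parabolic equation we obtain an $L^\infty$ counterpart of the estimates in \cite{FPS,FPS2}.

\begin{corollary}\label{cor:par}
Let $n\ge2$ and $3/2\le p<2$, and let $u$ be a viscosity solution of \eqref{eq:par} in $\Omega_T$.
\begin{itemize}
\item[(i)] If $\gamma\ge0$, then $D(|Du|^\gamma Du)\in L^\infty_\loc(\Omega_T)$. In particular, solutions of $u_t=\Delta_p^Nu$ have a locally bounded Hessian.
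\item[(ii)] If $-1<\gamma<0$ and $u_t\in L^\infty_\loc(\Omega_T)$, then $D^2u\in L^\infty_\loc(\Omega_T)$.
\end{itemize}
\end{corollary}

The solution $Ct+|x_1|^{1+1/(1+\gamma)}$ of \cite[Example 5.1]{FPS} shows that the power $\gamma$ in (i) cannot be lowered. For $p>2$ there are planar $p$-harmonic functions with unbounded Hessian \cite{IM}, so the upper bound on $p$ is necessary. The lower bound $3/2$ enters only through one algebraic inequality, Lemma~\ref{lem:alg}. We do not settle the range $1<p<3/2$.

We now describe the related literature. The general theory gives $C^{1,\beta}$ regularity of $p$-harmonic functions for some $\beta>0$ \cite{Di,Le,To}. It also gives $W^{2,2}$ regularity for $1<p<3+\frac2{n-2}$; see \cite{MW,DPZZ,Sa}. In the plane, Iwaniec and Manfredi \cite{IM} found the optimal regularity, and Manfredi, Sobral, Teixeira and Urbano \cite{MSTU} proved uniform higher order estimates. In higher dimensions more is known near $p=2$, by perturbation from the linear case. Andrade and Santos \cite{AS} obtained higher integrability of the Hessian for the normalized parabolic equation. Lee and Lee \cite{LL} and Oh \cite{Oh} studied the optimal gradient H\"older exponent for $p>2$ in a neighborhood of $2$ that depends on $n$. For $p<2$ near $2$, Kauranen and Siltakoski \cite{KS} constructed homogeneous solutions of degree slightly larger than $2$. Thus $\alpha$ in Theorem~\ref{thm:main} must tend to zero as $p\to2$. We know of no published proof that the Hessian is bounded for any $p\ne2$ when $n\ge3$.

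Our method belongs to the tradition of doubling variables \cite{IL}. On a single level set, our two-point function is the one from Andrews' noncollapsing theorem for mean curvature flow \cite{An}; see also \cite{ALM}. The use of Bony's strong maximum principle for such a function follows Brendle \cite{Br2}. The new ingredient is an extension of this function to points on different level sets, for which the maximum principle still works.

Section~\ref{sec:prel} collects known results, and Section~\ref{sec:plan} outlines the argument. Section~\ref{sec:two} contains the two-point computations. We prove Theorem~\ref{thm:liouville} in Section~\ref{sec:entire}, and Theorem~\ref{thm:main} and Corollary~\ref{cor:par} in Section~\ref{sec:remove}. The appendix proves the algebraic inequality.

\section{Preliminaries}\label{sec:prel}

We write $\Omega_T=\Omega\times(0,T)$ and $Q_r=B_r\times(-r^2,0]$, and $\|M\|$ is the operator norm of a matrix. A $p$-harmonic function is a continuous weak solution of $\operatorname{div}(|Du|^{p-2}Du)=0$. Viscosity solutions of \eqref{eq:par} are understood as in \cite[Section 2]{FPS}. For a unit vector $\nu$ let
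\[
A(\nu)=I+(p-2)\nu\otimes\nu.
\]
At a noncritical point of a $p$-harmonic function, put $\nu=Du/|Du|$, $M=D^2u$ and $b=M\nu-\la M\nu,\nu\ra\nu$. The equation and its derivative in a direction $v$ read
\begin{equation}\label{eq:diff}
\tr(A(\nu)M)=0,\qquad \tr\big(A(\nu)D^2\partial_vu\big)=2(2-p)\frac{\la b,Mv\ra}{|Du|}.
\end{equation}

We use the following known facts.
\begin{itemize}
\item[(F1)] For bounded $p$-harmonic functions \cite{Di,Le,To} and bounded solutions of \eqref{eq:par} \cite{IJS}, the interior H\"older norm of $Du$ is controlled in terms of the supremum of $|u|$. Schauder theory then controls higher derivatives near points where $|Du|$ is bounded below. A $p$-harmonic function is real analytic in $\{Du\ne0\}$.
\item[(F2)] A $C^1$ function that solves $\Delta_p^Nu=0$ classically in $\{Du\neq0\}$ is $p$-harmonic. Indeed, test functions with nonzero gradient suffice in the viscosity characterization of \cite{JLM}.
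\item[(F3)] If $\gamma\ge0$, solutions of \eqref{eq:par} satisfy $u_t\in L^\infty_\loc$. See \cite{LLYZ} for $\gamma>0$ and \cite[Theorem 1.1]{LY} for $\gamma=0$.
\item[(F4)] Let $V_i$ be finitely many smooth vector fields on a manifold, and let $F\le0$ be a smooth function with $\sum V_iV_iF\ge-C(|F|+|\nabla F|)$. A path that starts in $\{F=0\}$, and whose velocity is a smooth linear combination of the $V_i$, stays in $\{F=0\}$. This is Bony's strong maximum principle \cite{Bo}; see \cite[Chapter 9]{Br1}.
\end{itemize}

We also use an elementary observation. If a continuous vector field on a ball is $C^1$ off its zero set, with derivative of norm at most $L$ there, then it is $L$-Lipschitz.

\section{Plan of proof}\label{sec:plan}

\subsection{A two-point substitute for the Hessian}
For two points $x,y$ we always write
\[
z=x-y,\qquad \delta=u(x)-u(y),\qquad \xi=Du(x),\qquad \xi'=Du(y).
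\]
We denote the directions of $\xi,\xi'$ by $\nu,\nu'$, and $M=D^2u(x)$. The bound $D^2u\le I$ is equivalent to $\la\xi,z\ra-\delta\le\frac12|z|^2$. Suppose equality holds at some pair. For $p<2$ the second variation has a favorable sign if $\delta=0$, but it need not have one otherwise. We therefore weaken the inequality for points on different levels, and consider
\begin{equation}\label{eq:Psi}
\Psi_u(x,y)=\la\xi,z\ra-\delta-\frac12|z|^2-\frac{\delta^2}{|\xi|^2},\qquad \delta\ge0.
\end{equation}
The inequalities $\Psi_u\le0$ and $\Psi_{-u}\le0$ still control the full Hessian.

\subsection{Excluding equality}
An entire solution with bounded nonzero Hessian can be normalized so that these inequalities hold and are sharp. After rescaling and passing to a limit, equality is attained, possibly at an infinitesimal pair. Equality with $\delta>0$ is excluded by the second variation. In that computation we move $x$ and $y$ in parallel in all directions orthogonal to $\nu$ and $\nu'$, which is why the range of $p$ is independent of $n$.

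If equality holds with $\delta=0$, then exchanging $x$ and $y$ shows that $|\xi|=|\xi'|$. The strong maximum principle then forces $u=\frac12x_1^2+v(x_2,\dots,x_n)$ in a half-space, and the equation rules this out. The resulting Liouville theorem gives the local estimates by compactness.

\section{The two-point inequality, the key estimate and auxiliary lemmas}\label{sec:two}

From now on $3/2\le p<2$, unless stated otherwise. A pair $x\ne y$ is \emph{admissible} for $u$ if $\xi\ne0$ and $\delta\ge0$. Let $\K$ be the class of $p$-harmonic functions $u$ in $\R^n$ such that $\Psi_u\le0$ and $\Psi_{-u}\le0$ on their respective admissible pairs. A \emph{contact pair} of $u\in\K$ is an admissible pair with $\Psi_u=0$.

The class $\K$ is invariant under changing sign, adding constants, rigid motions, and the scaling $u\mapsto r^{-2}u(r\,\cdot)$. So we may normalize $|\xi|=1$ at any given noncritical point.

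\subsection{Infinitesimal pairs}

\begin{lemma}\label{lem:diag}
Let $u\in\K$. At each noncritical point,
\begin{equation}\label{eq:hess}
\pm M\le I+2\nu\otimes\nu.
\end{equation}
If $\la Me,e\ra=1+2\la\nu,e\ra^2$ for a unit vector $e$, then $e\perp\nu$.
\end{lemma}

\begin{proof}
Normalize $|\xi|=1$, and let $e$ be a unit vector with $c=\la\nu,e\ra>0$. For small $d>0$ the pair $(x,x-de)$ is admissible, and
\[
\Psi_u(x,x-de)=\tfrac12(u_{ee}-1-2c^2)d^2+\big(cu_{ee}-\tfrac16u_{eee}\big)d^3+O(d^4).
\]
This expansion, its analogue for $-u$, and continuity in $e$ give \eqref{eq:hess}.

Suppose $u_{ee}=1+2c^2$. Then \eqref{eq:hess} implies $Me=e+2c\nu$. The function $1+2\la\nu,e\ra^2-u_{ee}$ has a minimum at $x$, so
\[
u_{eee}=4c\big(u_{ee}-c\la Me,\nu\ra\big)=4c(1-c^2).
\]
The coefficient of $d^3$ is then $c(1+8c^2)/3>0$, a contradiction. If $c<0$, replace $e$ by $-e$.
\end{proof}

Thus $Du$ is $3$-Lipschitz for $u\in\K$. A sequence in $\K$ with $u_k(0)=0$ and $|Du_k(0)|=1$ has a subsequence converging in $C^1_\loc$, and smoothly near $0$. The limit belongs to $\K$: the inequality passes to the limit at pairs with $\delta>0$, and these are dense among the admissible pairs.

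\subsection{The key estimate}
The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:alg}
Let $3/2\le p\le2$ and $0<\tau\le\tau_0:=(\sqrt3-1)/2$. Given unit vectors $\nu,\nu'$, put
\[
\mu=1+2\tau,\qquad E=1+2\tau^2,\qquad \eta=(1-2\tau-2\tau^2)^{1/2}\nu'.
\]
Let $M$ be a symmetric matrix satisfying \eqref{eq:hess} and $M(E\nu-\eta)=\mu\nu-\eta$, and let $b=M\nu-\la M\nu,\nu\ra\nu$. Then there are finitely many vectors $X_i,Y_i$ with
\[
\sum_iX_i\otimes X_i=A(\nu),\qquad \sum_iY_i\otimes Y_i=A(\nu'),
\]
for which
\begin{equation}\label{eq:E}
\E:=2(p-2)\la b,\eta\ra+2\sum_i\Big(\la(M-I)X_i,X_i-Y_i\ra+\tau^2|MX_i|^2-N_i^2\Big)>0.
\end{equation}
Here $N_i=\la\nu-2\tau M\nu,X_i\ra-\mu^{-1}\la\eta,Y_i\ra$.
\end{lemma}

\begin{lemma}\label{lem:interior}
No $u\in\K$ has a contact pair with $\delta>0$.
\end{lemma}

\begin{proof}
Such a pair is a local maximum of $\Psi_u$. Normalize $\xi=\nu$, put $\tau=\delta$ and $\eta=\nu-z$, and define $\mu,E$ as above. The conditions $\Psi_u=0$, $D_y\Psi_u=0$ and $D_x\Psi_u=0$ become
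\[
|\eta|^2=1-2\tau-2\tau^2,\qquad \mu\xi'=\eta,\qquad M(E\nu-\eta)=\mu\nu-\eta.
\]
In particular $\tau\le\tau_0$.

Assume first that $\xi'\ne0$, and put $M'=D^2u(y)$. The second derivative of $\Psi_u$ in a direction $(X,Y)$ is nonpositive:
\begin{equation}\label{eq:second}
\begin{aligned}
0\ge{}&D^3u(x)(E\nu-\eta,X,X)+2\la(M-I)X,X-Y\ra+|X|^2-|Y|^2\\
&-\mu\big(\la MX,X\ra-\la M'Y,Y\ra\big)+2\tau^2|MX|^2\\
&-2\big(\la\nu-2\tau M\nu,X\ra-\la\xi',Y\ra\big)^2.
\end{aligned}
\end{equation}
Sum this over the vectors of Lemma~\ref{lem:alg}. By \eqref{eq:diff}, the third derivatives contribute $2(p-2)\la b,\eta\ra$, and the terms multiplied by $\mu$ contribute zero. Also $\sum|X_i|^2=\sum|Y_i|^2$. We obtain $\E\le0$, contradicting \eqref{eq:E}.

Now let $\xi'=0$. Since $u\in C^{1,1}$, we have $D^2u=0$ almost everywhere on the critical set. So at almost every point there is a unit vector $\nu'$ with $Du=|Du|\nu'$ and $\tr(A(\nu')D^2u)=0$. The function $\Psi_u$ is $C^{1,1}$ near the contact pair. Subtract a quartic to make the maximum strict, and apply Jensen's lemma \cite[Lemma A.3]{CIL}. This gives pairs $(x_k,y_k)\to(x,y)$ at which $D^2\Psi_u\le o(1)I$, where each $y_k$ is a point of the kind just described. Along a subsequence, $D^2u(y_k)\to M'$ and $\nu_k'\to\nu'$. Then \eqref{eq:second} holds and $\tr(A(\nu')M')=0$. Lemma~\ref{lem:alg} with $\tau=\tau_0$ gives the same contradiction.
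\end{proof}

\subsection{Pairs on one level set}
Put
\[
F_\lambda(x,y)=\la\xi,z\ra-\frac\lambda2|z|^2.
\]
Where $\xi,\xi'\ne0$ and $\nu\ne\nu'$, define
\[
\mu=\frac{|\xi|}{|\xi'|},\quad f=\frac{\nu-\nu'}{|\nu-\nu'|},\quad
X_i=A(\nu)^{1/2}e_i,\quad Y_i=\mu(I-2f\otimes f)X_i,
\]
and let $V_i=(X_i,Y_i)$ for $i=1,\dots,n$. The reflection $I-2f\otimes f$ exchanges $\nu$ and $\nu'$. Hence $\sum Y_i\otimes Y_i=\mu^2A(\nu')$, and
\begin{equation}\label{eq:tangent}
V_i\delta=0,\qquad \sum_iD^2\delta(V_i,V_i)=0.
\end{equation}

\begin{lemma}\label{lem:level}
Let $u\in\K$ and $\frac12\le\lambda\le2$, and put $Z=DF_\lambda-\mu D\delta$. Then
\begin{align*}
\sum_iD^2F_\lambda(V_i,V_i)\ge{}&\lambda\big(2(p-1)(\mu-1)+(p-n)(\mu-1)^2\big)\\
&-4(2-p)(1-\lambda)_+-\frac{C(1+\mu)|Z|}{|\xi|\,|\nu-\nu'|}.
\end{align*}
\end{lemma}

\begin{proof}
Normalize $|\xi|=1$. Write $A=A(\nu)$ and $f=c\nu+v$ with $v\perp\nu$, so that $\nu-\nu'=2cf$. We have $X_i-Y_i=(1-\mu)X_i+2\mu\la f,X_i\ra f$. By \eqref{eq:diff}, the sum in the lemma equals
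\begin{equation}\label{eq:levelsum}
4\mu\la Af,(M-\lambda I)f\ra-\lambda(n+p-2)(\mu-1)^2+2(2-p)\la b,Mz\ra.
\end{equation}
The two components of $Z$ are $(M-\lambda I)z-(\mu-1)\nu$ and $\lambda z-2cf$. Since $\|M\|\le3$, it follows that
\[
(M-\lambda I)f=\frac{\lambda(\mu-1)}{2c}\,\nu+O(|Z|/c),\qquad
\la b,Mz\ra=2c\la b,v\ra+O(|Z|).
\]
Taking the inner product of the first identity with $v$ and using \eqref{eq:hess}, we get
\[
c\la b,v\ra=\lambda|v|^2-\la Mv,v\ra+O(|Z|/c)\ge-(1-\lambda)_+-C|Z|/c.
\]
Insert these relations and $\la Af,\nu\ra=(p-1)c$ into \eqref{eq:levelsum}.
\end{proof}

\section{Entire solutions with bounded Hessian}\label{sec:entire}

Two cases of equality remain. We exclude them in the next two lemmas and then prove Theorem~\ref{thm:liouville}.

\begin{lemma}\label{lem:nocontact}
No $u\in\K$ has a contact pair.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:interior}, a contact pair $(x,y)$ satisfies $\delta=0$ and $F:=F_1=0$.

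\emph{Step 1: the gradients have equal length.} Let $B$ be the open ball with center $x-\xi$ and radius $|\xi|$. It is the set where $F(x,\cdot)>0$, and $x,y\in\partial B$. Since $\Psi_u\le0$, the function $u$ omits the value $u(x)$ in $B$. It is smaller than $u(x)$ at $x-t\xi$ for small $t>0$, hence throughout $B$. Thus $y$ maximizes $u$ in $\overline B$, and $\xi'$ is a nonnegative multiple of the outer normal $\xi-z$.

In $B$ we have $\delta+\delta^2/|\xi|^2\ge F(x,\cdot)$, and both sides vanish at $y$. Differentiating along the radius gives $|\xi'|\ge|\xi|$. Hence $\mu\le1$ and $\mu\xi'=\xi-z$. The reversed pair $(y,x)$ is admissible too, so
\[
\frac{|z|^2}{2\mu}=\la\xi',-z\ra\le\frac{|z|^2}2.
\]
Therefore every contact pair has $\mu=1$ and $f=z/|z|$.

\emph{Step 2: propagation.} Near a contact pair, $\mathcal H=\{\delta=0\}$ is a smooth hypersurface on which $F\le0$, and the fields $V_i$ are smooth and tangent to it. Write the tangential gradient as $\nabla F=DF-\kappa D\delta$, where $\kappa$ is close to $1$. Put $\rho=|F|+|\nabla F|$. Then
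\[
\kappa\xi'=\xi-z+O(\rho),\qquad |\xi-z|^2=|\xi|^2-2F.
\]
Hence $\kappa=\mu+O(\rho)$ and $|Z|\le C\rho$. The inequality for the reversed pair gives
\[
\tfrac\mu2|z|^2\ge\la\mu\xi',-z\ra=\tfrac12|z|^2+O(\rho),
\]
so $\mu-1\ge-C\rho$. As $\mu$ is close to $1$, Lemma~\ref{lem:level} and \eqref{eq:tangent} yield
\[
\sum_iV_iV_iF=\sum_i\big(D^2F(V_i,V_i)+\la Z,D_{V_i}V_i\ra\big)\ge-C\rho.
\]

Move $x$ along any short segment, and move $y$ according to $\dot y=\mu(I-2f\otimes f)\dot x$. By (F4), the pair remains a contact pair. By Step 1, $\dot z=2\la f,\dot x\ra f$ is parallel to $z$. Thus $f$ and $\la f,x+y\ra$ are constant. Choose coordinates with $f=e_1$ and $x_1+y_1=0$. Then $F=0$ says that $u_{x_1}=x_1$, and this holds in an open subset of $\{x_1>0\}$.

\emph{Step 3: contradiction.} The identity $u_{x_1}=x_1$ keeps $Du$ away from zero, so analytic continuation extends it to the whole half-space $\{x_1>0\}$. There $u=\frac12x_1^2+v(x_2,\dots,x_n)$, and the equation reads
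\[
(x_1^2+|Dv|^2)(1+\Delta v)+(p-2)\big(x_1^2+\la D^2vDv,Dv\ra\big)=0.
\]
Comparing powers of $x_1$ and using $p\ne2$, we find that
\[
\Delta v=1-p,\qquad \la D^2vDv,Dv\ra=|Dv|^2\qquad\text{in }\R^{n-1}.
\]
The entries of $D^2v$ are bounded and harmonic, hence constant. The trace is negative, so $D^2v$ has a negative eigenvalue. Far out along a corresponding eigenvector, $\la D^2vDv,Dv\ra<0$. This contradicts the second identity.
\end{proof}

\begin{lemma}\label{lem:notangent}
Let $u\in\K$. At each noncritical point, $u_{ee}<1$ for every unit vector $e\perp\nu$.
\end{lemma}

\begin{proof}
Suppose that $u_{ee}=1$ at some such point $x$. For small $\eps>0$ let
\[
\Lambda=\sup\Big(\frac{2\la\xi,z\ra}{|z|^2}+\eps\frac{|z|}{|\xi|}\Big),
\]
where the supremum is over all functions in $\K$ and all pairs with $\delta=0$ and $0<|z|\le3|\xi|$. The first quotient is always at most $1$. Along a smooth curve $y(t)$ in the level set through $x$, with $y(0)=x$ and $\dot y(0)=e$, this quotient extends smoothly to $t=0$ with value $1$. It is therefore $1+O(t^2)$, and so $1<\Lambda\le1+3\eps$.

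By compactness, the supremum is attained for some function and some pair with $|\xi|=1$ and $d:=|z|>0$. As $\eps\to0$ we have $d\to0$, since otherwise a limit would have a contact pair. In particular $|\xi'-\xi|\to0$ and $\mu\to1$. All error terms below refer to this limit.

Put $\lambda=\Lambda-\frac32\eps d$ and, regarding $d$ as a constant,
\[
\Pi(x,y)=\frac{\eps|z|^3}{2|\xi|}-\frac34\eps d|z|^2.
\]
Then $F_\lambda+\Pi$ has a local maximum on $\{\delta=0\}$ at our pair. At that pair, $D_y\Pi=0$, $D_x\Pi=O(\eps d^3)$ and
\[
D^2\Pi(V_i,V_i)=\tfrac32\eps d\,\la z/d,X_i-Y_i\ra^2+O(\eps d^2).
\]
Let $\kappa$ be the Lagrange multiplier, so that $D(F_\lambda+\Pi)=\kappa D\delta$. Since $2\la\xi,z\ra=(\Lambda-\eps d)d^2$, we have
\[
\kappa\xi'=\xi-\lambda z,\qquad |\xi-\lambda z|^2=1-\tfrac12\lambda\eps d^3.
\]
Thus $\kappa=\mu+O(\eps d^3)$, $Z=O(\eps d^3)$ and $\nu-\nu'=\lambda z+O(\eps d^3)$. In particular the $V_i$ are defined, $f-z/d\to0$, and $\la f,\nu\ra\to0$. It follows that
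\[
\sum_iD^2\Pi(V_i,V_i)=(6+o(1))\eps d.
\]
The inequality for the reversed pair gives
\[
\tfrac\kappa2d^2\ge\la\kappa\xi',-z\ra=\tfrac12(\Lambda-2\eps d)d^2,
\]
so $\mu-1\ge-(2+o(1))\eps d$. Also $1-\lambda\le\frac32\eps d$. The second order condition at the constrained maximum, \eqref{eq:tangent} and Lemma~\ref{lem:level} now give
\[
0\ge\frac1{\eps d}\sum_iD^2(F_\lambda+\Pi)(V_i,V_i)\ge6-4(p-1)-6(2-p)+o(1).
\]
The right side tends to $2(p-1)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
Consider the supremum of
\[
\frac{\la\xi,z\ra-\delta}{\frac12|z|^2+\delta^2/|\xi|^2}
\]
over the admissible pairs of $u$ and of $-u$. It is at most the Lipschitz constant of $Du$. If $u$ is not affine, then $D^2u\ne0$ at some noncritical point, and the supremum is positive. Multiplying $u$ by a constant, we make it equal to $1$. Then $u\in\K$.

Take a maximizing sequence, and use the invariances of $\K$ to arrange $x_k=0$, $u_k(0)=0$ and $|Du_k(0)|=1$. The quotient is at most $2/|z_k|$, so $z_k$ is bounded. Pass to limits $u_k\to u_\infty\in\K$ and $z_k\to z$. If $z\ne0$, then $u_\infty$ has a contact pair, contrary to Lemma~\ref{lem:nocontact}. If $z=0$, we may assume $z_k/|z_k|\to e$. Smooth convergence near $0$ gives $\la D^2u_\infty(0)e,e\ra=1+2\la\nu,e\ra^2$. This is excluded by Lemmas~\ref{lem:diag} and~\ref{lem:notangent}.
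\end{proof}

\section{Removing the assumption on the Hessian}\label{sec:remove}

\subsection{A priori estimate and regularization}

\begin{lemma}\label{lem:decay}
There is $\eps=\eps(n,p)\in(0,1)$ with the following property. If $u$ is $p$-harmonic in $B_r(x_0)$, its gradient is $L$-Lipschitz there, and $0<|Du(x_0)|\le\eps Lr$, then $\|D^2u(x_0)\|\le L/4$.
\end{lemma}

\begin{proof}
By scaling, let $x_0=0$, $u(0)=0$ and $L=r=1$. Suppose there are counterexamples $u_k$ with $r_k=|Du_k(0)|\to0$. A subsequence of $r_k^{-2}u_k(r_k\,\cdot)$ converges to an entire $p$-harmonic function with Lipschitz gradient. The gradients at $0$ have length $1$, so the convergence is smooth near $0$. The Hessian of the limit at $0$ has norm at least $1/4$, contradicting Theorem~\ref{thm:liouville}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: solutions without critical points.} Let $U$ be $p$-harmonic near $\overline B_1$, with $0<|DU|\le1$. Let $x_0$ maximize $(1-|x|)\|D^2U(x)\|$, and assume that the maximum is positive. Put $r=(1-|x_0|)/2$ and $L=2\|D^2U(x_0)\|$. Then $\|D^2U\|\le L$ in $B_r(x_0)$, and Lemma~\ref{lem:decay} forces $\eps Lr<1$. Hence
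\begin{equation}\label{eq:apriori}
(1-|x|)\|D^2U(x)\|\le1/\eps\qquad\text{in }B_1.
\end{equation}

\emph{Step 2: regularization.} Assume $\|u\|_{L^\infty(B_1)}\le1$. For $0<\kappa<1$, let $u^\kappa$ minimize $\int_{B_{7/8}}(\kappa^2+|Dv|^2)^{p/2}\,dx$ with boundary values $u$. Then $|u^\kappa|\le1$. By lower semicontinuity and uniqueness of minimizers, $u^\kappa\to u$ weakly in $W^{1,p}$ as $\kappa\to0$. As in \cite[Lemma 2.3]{Oh}, we observe that
\[
U(x,x_{n+1})=u^\kappa(x)+\kappa x_{n+1}
\]
is $p$-harmonic in $n+1$ variables and has no critical points. By (F1), its gradient is locally bounded uniformly in $\kappa$. Apply \eqref{eq:apriori} in dimension $n+1$ on small balls, and let $\kappa\to0$. We obtain $L=L(n,p)$ such that $|Du|\le L$ and $Du$ is $L$-Lipschitz in $B_{3/4}$.

\emph{Step 3: H\"older continuity.} Put $\vartheta=\eps/4$, $r_k=\vartheta^k/4$ and $L_k=4^{-k}L$. Define $\alpha\in(0,1)$ by $\vartheta^\alpha=1/4$, so that $L_k=Cr_k^\alpha$. Fix $x_0\in B_{1/2}$. Suppose that $Du$ is $L_k$-Lipschitz in $B_{r_k}(x_0)$ and that
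\begin{equation}\label{eq:small}
|Du(x_0)|\le\vartheta L_kr_k.
\end{equation}
For $x\in B_{r_{k+1}}(x_0)$ we then have $|Du(x)|\le\eps L_kr_k/2$. Lemma~\ref{lem:decay} in $B_{r_k/2}(x)$ gives $\|D^2u(x)\|\le L_{k+1}$ whenever $Du(x)\neq0$. So $Du$ is $L_{k+1}$-Lipschitz in $B_{r_{k+1}}(x_0)$.

If $Du(x_0)=0$, the iteration never stops. Then $D^2u(x_0)$ exists and is zero, and $\|D^2u(x)\|\le C|x-x_0|^\alpha$ in $B_{1/2}$.

Otherwise let $k$ be the first index at which \eqref{eq:small} fails. Then $|Du|$ is comparable to $L_kr_k$ in $B_{\vartheta r_k/2}(x_0)$. By (F1) and scaling, $|D^3u|\le Cr_k^{\alpha-1}$ in $B_{\vartheta r_k/4}(x_0)$. For $x\in B_{1/2}$ outside this last ball, the Lipschitz bounds already obtained show that $\|D^2u(x)\|$ and $\|D^2u(x_0)\|$ are both at most $C|x-x_0|^\alpha$. In all cases,
\[
\|D^2u(x)-D^2u(x_0)\|\le C|x-x_0|^\alpha.
\]
Translation and scaling give the remaining assertions throughout $B_1$.
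\end{proof}

\subsection{Passing to the parabolic equation}

\begin{proof}[Proof of Corollary~\ref{cor:par}]
In both cases $Du$ and $u_t$ are locally bounded, by (F1), (F3) and the hypothesis in (ii). Put $\gamma_+=\max\{\gamma,0\}$ and $\sigma=1/(1+\gamma_+)$. By the observation at the end of Section~\ref{sec:prel}, it suffices to bound $|Du|^{\gamma_+}\|D^2u\|$ at noncritical points, uniformly on compact subsets of $\Omega_T$.

We claim that there are $\vartheta,\eps\in(0,1/4)$ such that every solution $v$ in $Q_1$ with
\begin{equation}\label{eq:norm}
|Dv|\le1,\qquad |v_t|\le\eps
\end{equation}
and $|Dv(0,0)|\le\eps$ satisfies $|Dv|\le\vartheta$ in $B_\vartheta\times(-1/4,0]$. Consider such solutions with $v(0,0)=0$ and $\eps\to0$. By (F1), a subsequence converges uniformly in $Q_{1/2}$ together with the spatial gradients. The limit $h$ is independent of time, and $Dh(0)=0$. By (F1) and (F2), $h$ is $p$-harmonic. Theorem~\ref{thm:main} gives $|Dh(x)|\le C|x|^{1+\alpha}$ in $B_{1/4}$, with $C=C(n,p)$. If we fix $\vartheta$ with $C\vartheta^\alpha\le1/2$, the claim follows by contradiction.

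Fix a noncritical point $(x_0,t_0)$ in a compact set, and let $m\ge1$ bound $|Du|$ near that set. For a uniformly small $r$, the solution
\[
v(x,t)=(mr)^{-1}u(x_0+rx,\,t_0+m^{-\gamma}r^2t)
\]
satisfies \eqref{eq:norm}. As long as $|Dv(0,0)|\le\eps$, replace $v$ by
\[
\vartheta^{-1-\sigma}v(\vartheta x,\vartheta^{2-\gamma\sigma}t).
\]
This is again a solution. It satisfies \eqref{eq:norm} by the claim, since $\sigma\le1$, $2-\gamma\sigma\ge1$ and $\sigma(1+\gamma)\le1$. The replacement multiplies $|Dv(0,0)|$ by $\vartheta^{-\sigma}$ and preserves the value of $|Dv|^{\gamma_+}\|D^2v\|$ at the origin. After finitely many steps $\eps<|Dv(0,0)|\le1$, and (F1) then gives $\|D^2v(0,0)\|\le C(n,p,\gamma)$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:alg}}\label{app}

The hypotheses on $M$ do not involve $p$, while $A(\nu)$, $A(\nu')$ and the first term of $\E$ are affine in $p$. Suppose we have suitable families of vectors for $p=2$ and for $p=3/2$. Multiplying them by $\sqrt{2p-3}$ and $\sqrt{4-2p}$ and joining them gives a suitable family for any intermediate $p$. We may therefore assume
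\[
P:=p-1\in\{1,\tfrac12\}.
\]
In each case we reduce \eqref{eq:E} to an inequality in the single variable $\tau$, which we check by monotonicity on finitely many intervals.

\subsection{Choice of the vectors}
Define the following functions of $\tau$:
\begin{gather*}
R=\frac{|\eta|}E,\qquad \theta=1-R^2=\frac{2\tau(1+3\tau+2\tau^3)}{E^2},\qquad L=\sqrt{1+\theta},\\
g=\frac{\mu-E}E=\frac{2\tau(1-\tau)}E,\qquad J=\frac{2g}\theta,\qquad
\ell=1-2\tau-\tau J=R^2(E-\tau J).
\end{gather*}
Choose an orthonormal basis in which $e_1$ has the direction of $E\nu-\eta$ and
\[
\nu=ce_1+se_2,\qquad \nu'=c'e_1+s'e_2.
\]
Put $d_\pm=c\pm Rc'$. Then $s=Rs'$, $E\nu-\eta=Ed_-e_1$ and $d_+d_-=\theta$. Hence $d_\pm>0$, $c\ge|c'|$ and $c^2\ge\theta$. Let $j=g/(cd_-)$ and $q=jc^2$. Then
\begin{equation}\label{eq:jq}
2jc=Jd_+,\qquad 4q=2g+Jd_+^2,\qquad \frac g{1+R}\le q\le j\le J.
\end{equation}

The matrix $S=I+j\nu\otimes\nu-M$ satisfies $Se_1=0$. By \eqref{eq:hess} it is nonnegative on $\nu^\perp$, hence on $\R^n$. Also $S\le2I+(2+j)\nu\otimes\nu$. Minimizing this last quadratic form in the direction $e_1$, we find that on $e_1^\perp$
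\[
0\le S\le\bar S:=\operatorname{diag}(\bar\sigma,2,\dots,2),\qquad
\bar\sigma=\frac{8+2j}{2+2c^2+q}\ge2.
\]
Write $Se_2=\sigma e_2+\omega$, where $\omega\perp e_1,e_2$. Since $S\bar S^{-1}S\le S$,
\begin{equation}\label{eq:omega}
0\le\sigma\le\bar\sigma,\qquad |\omega|^2\le2\sigma(1-\sigma/\bar\sigma).
\end{equation}

Let $a=(1-(1-P)s^2)^{1/2}$ and $a'=(1-(1-P)s'^2)^{1/2}$. We take $X_i=Y_i=e_i$ for $3\le i\le n$, and
\[
X_1=\frac{\sqrt P}{a}e_1,\quad Y_1=-\frac{\sqrt P}{a'}e_1,\quad
X_2=\frac{A(\nu)e_2}a,\quad Y_2=\frac{A(\nu')e_2}{a'}.
\]
These vectors have the required sums of tensor squares, because the upper left $2\times2$ blocks of $A(\nu)$ and $A(\nu')$ have determinant $P$. Put
\[
\lambda=\frac a{a'}\in[1,L],\qquad m=\frac{\lambda E}\mu-1+2\tau,\qquad t=a^2\sigma-Pjs^2.
\]
Substituting $M=I+j\nu\otimes\nu-S$ and using \eqref{eq:jq}, we obtain
\begin{align*}
2(p-2)\la b,\eta\ra&=(1-P)Es^2(d_-^2+\theta)\sigma,\\
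2\sum\la SX_i,X_i-Y_i\ra&=2a(a-a')\sigma,\\
2j\sum\la\nu,X_i\ra\la\nu,X_i-Y_i\ra&=\frac P{a^2}\big(2gaa'+2ja(a-a')+\lambda Jd_+^2\big),\\
\sum|MX_i|^2&\ge\frac P{a^2}\Big(1+g+\frac{J(2+J)}4d_+^2\Big)+\frac{(t-a^2)^2}{a^2}+|\omega|^2.
\end{align*}
In the last line we kept only the $e_2$ components of $MX_i$ for $i\ge2$. Furthermore,
\[
N_1=\frac{\sqrt P}a(\ell d_++mRc'),\quad N_2=\frac sa\big(2\tau(t-Pq)-Pm\big),\quad N_i=2\tau s\omega_i\ \ (i\ge3).
\]
We use $2Rc'd_+=d_+^2-\theta$ and $a(a-a')=\frac{\lambda}{1+\lambda}(1-P)\theta s'^2$, and set
\[
B=\lambda J-2\ell(\ell+m)+\tau^2J(1+J/2).
\]
Adding the terms gives
\begin{equation}\label{eq:master}
\begin{aligned}
\frac{a^2}P\E\ge{}&2gaa'+2\tau^2(1+g)+Bd_+^2+2m(\ell\theta-mR^2c'^2)\\
&+\frac{1-P}Ps'^2\Big[a^2\sigma ER^2(d_-^2+\theta)-\frac{2\lambda\theta}{1+\lambda}(t-Pq)\Big]\\
&+\frac{2\tau^2}P\Big[(t-a^2)^2-4s^2\Big(t-Pq-\frac{Pm}{2\tau}\Big)^2+a^2(1-4s^2)|\omega|^2\Big].
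\end{aligned}
\end{equation}

\subsection{Bounds for the coefficients}
On $(0,\tau_0]$ the functions $R$, $ER^2$ and $g/\tau^2$ decrease. The functions $\theta$ and $g$ increase; indeed $g'=2R^2$. Directly from the definitions,
\[
\max\{\tau,2\tau-3\tau^2\}\le g\le\tau_0,\qquad E/\mu\ge0.73,\qquad 2\tau\le\theta\le2.84\tau.
\]
For the last bound, note that
\[
1.42E^2-(1+3\tau+2\tau^3)=(0.42-3\tau+5.5\tau^2)+\tau^2(0.18-2\tau+5.68\tau^2),
\]
and that both quadratics have negative discriminant.

Put $W=1+4\tau+2\tau^2$. Then
\begin{equation}\label{eq:J}
\frac2W\le J\le\frac2{1+4\tau},\qquad \ell\ge\frac45R^2.
\end{equation}
After clearing denominators, the bounds for $J$ reduce to $1-2\tau-2\tau^2\ge0$ and $1-2\tau+4\tau^2\ge0$. The bound for $\ell$ then follows from $0.2-1.2\tau+2\tau^2>0$.

Next, with $B_0=8\tau/(1+7\tau)$,
\begin{equation}\label{eq:B}
B\ge B_0+2\tau(\lambda-1).
\end{equation}
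Indeed, \eqref{eq:J} gives $\ell\le(1-6\tau^2-4\tau^3)/W$ and $0\le E/\mu-\tau J\le(1+8\tau^3)/W$. So at $\lambda=1$ we have $B\ge8\tau(1+2.5\tau+12\tau^4)/W^2$. This is at least $B_0$, because
\begin{align*}
&\tau^{-1}\big((1+2.5\tau+12\tau^4)(1+7\tau)-W^2\big)\\
&\qquad=84(\tau^2-0.1)^2+8\tau(\tau-0.25)^2+(0.66-3\tau+4.8\tau^2)>0.
\end{align*}
Moreover, $B$ is affine in $\lambda$ with slope
\[
J-\frac{2E\ell}\mu\ge2\tau+\frac{2\tau(1-4\tau^2)(1-2\tau-2\tau^2)}{\mu W}\ge2\tau.
\]

Finally, $(LE/\mu)^2=1+2\tau(3\tau+4\tau^3-1)/\mu^2\le1+0.3\tau$. With $m_0=6\tau^2/\mu\le1.27\tau$, it follows that
\begin{equation}\label{eq:m}
\begin{gathered}
m_0+0.73(\lambda-1)\le m\le2.15\tau,\\
2m(\ell\theta-mR^2)\ge2mR^2(1.6\tau-m)\ge-2.4\tau^2R^2.
\end{gathered}
\end{equation}

\subsection{The case $p=2$}
Here $a=a'=\lambda=1$ and $m=m_0$. Put $\beta=3\tau/\mu$. The fourth term in \eqref{eq:master} is nonnegative by \eqref{eq:m}. It therefore suffices to prove
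\begin{equation}\label{eq:goal1}
\Phi:=4s^2(t-q-\beta)^2-(t-1)^2+(4s^2-1)|\omega|^2<\frac g{\tau^2}+1+g+\frac{B_0d_+^2}{2\tau^2}.
\end{equation}
By \eqref{eq:J}, $j+\beta\le2$. Hence $\chi:=t-q-\beta=\sigma-j-\beta$ satisfies
\[
-2\le\chi\le\frac4{1+c^2},\qquad |t-1-\chi|\le1.
\]
If $s^2\le1/4$, then $|\chi|\le16/7$, and
\[
\Phi\le\chi^2-(|\chi|-1)_+^2\le\frac{25}7<\frac1{\tau_0}+1\le\frac g{\tau^2}+1.
\]

Now let $s^2\ge1/4$. By \eqref{eq:omega}, we may replace $|\omega|^2$ in $\Phi$ by $\sigma(\bar\sigma-\sigma)$. This makes $\Phi$ affine in $\sigma$, so it is enough to consider $\sigma=0$ and $\sigma=\bar\sigma$. At $\sigma=0$,
\[
\Phi\le16R^2-1\le\frac{16(1-2\tau)}E-1\le\frac2{\tau E}-1<\frac g{\tau^2}+1.
\]
At $\sigma=\bar\sigma$ we have $\chi\ge0$ and
\[
t=2+s^2\,\frac{4-(2+j)q}{4-2s^2+q}.
\]
Suppose that $s^2\le\varrho\le1$, $0\le q_1\le q$, $0\le\beta_1\le\beta$ and $q_1+\beta_1\le1$. The function $4\varrho(t-q_1-\beta_1)^2-(t-1)^2$ is nondecreasing for $t\ge q_1+\beta_1$. Therefore
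\[
\Phi\le\Phi^*(\varrho,q_1,\beta_1):=4\varrho(T-q_1-\beta_1)^2-(T-1)^2,\qquad
T=2+\varrho\,\frac{4-2q_1}{4-2\varrho+q_1}.
\]

With $\zeta=d_+^2/\theta$ we have $q=g(1+\zeta)/2$ and $c^2=\theta(1+\zeta)^2/(4\zeta)$. If $\zeta\le3/8$, then $s^2\le1-\frac54\theta$ and $q\ge g/2$. If $\zeta\ge3/8$, then $s^2\le1-\theta$, $q\ge\frac{11}{16}g$, and the last term of \eqref{eq:goal1} is at least $3/(1+7\tau)$. So for $\tau_1\le\tau\le\tau_2$, the right side of \eqref{eq:goal1} exceeds the left by at least
\[
\frac{g(\tau_2)}{\tau_2^2}+1+g-\max\Big\{\Phi^*\big(1-\tfrac54\theta,\tfrac12g,\beta\big),\ \Phi^*\big(1-\theta,\tfrac{11}{16}g,\beta\big)-\frac3{1+7\tau_2}\Big\},
\]
where $g,\theta,\beta$ without an argument are evaluated at $\tau_1$. The table gives lower bounds for this number. In each column $\tau_1$ is the preceding value of $\tau_2$, starting from $\tau_1=0$.
\[
\begin{array}{c|cccccc}
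\tau_2&0.035&0.05&0.06&0.07&0.08&0.09\\
\text{bound}&1.0&2.2&1.8&0.7&0.2&0.2\\ \hline
\tau_2&0.1&0.115&0.13&0.15&0.21&\tau_0\\
\text{bound}&0.5&0.2&1.2&1.7&0.5&1.6
\end{array}
\]
This proves \eqref{eq:goal1}.

\subsection{The case $p=3/2$}
Here $2a^2=1+c^2$ and $2a'^2=1+c'^2$. We have
\[
a^2\bar\sigma=2+\frac{js^2}{2+2c^2+q}\le T:=2+\frac{js^2}2,
\]
so \eqref{eq:omega} gives $a^2|\omega|^2\le a^2\sigma(T-a^2\sigma)$. In the last line of \eqref{eq:master} we use
\[
(t-a^2)^2\ge t-a^2-\tfrac14,\qquad a^2(1-4s^2)|\omega|^2\ge-4s^2a^2\sigma(T-a^2\sigma).
\]
The resulting lower bound is affine in $a^2\sigma\in[0,T]$. We show that it is positive at both endpoints.

\emph{The endpoint $\sigma=0$.} Since $j\le2$, the last line contributes at least
\[
-\tau^2(5+2R^2)-8\tau^2j^2s^2-2m^2R^2s'^2.
\]
By \eqref{eq:jq}, \eqref{eq:J} and $c^2\ge2\tau$, we have $8\tau^2j^2s^2\le\tau J^2d_+^2\le Bd_+^2$. The second line is nonnegative, and $2aa'\ge L\ge1+0.8\tau$. By \eqref{eq:m}, the total is at least
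\[
g(E+0.8\tau)-3\tau^2-4.4\tau^2R^2\ge\tau(2-8.6\tau+8.8\tau^2)>0.
\]

\emph{The endpoint $a^2\sigma=T$.} Here $t=2$. Put $q_0=g/(1+R)$. Since $q_0\le q\le2$, $\lambda\le L$ and $m\le2.15\tau$, the lower bound is at least
\begin{equation}\label{eq:end}
\begin{aligned}
&2gaa'+\tau^2(5+2g+2s^2)+Bd_+^2+2m\ell\theta s'^2-2.4\tau^2c'^2\\
&+s'^2\Big[2ER^2(d_-^2+\theta)-\frac{L\theta}{1+L}(4-q_0)-R^2(8\tau-2\tau q_0-m)^2\Big].
\end{aligned}
\end{equation}
We eliminate the angles by three estimates.

First, $2aa'=((2-R^2s'^2)(2-s'^2))^{1/2}$ is concave in $s'^2$, so $2aa'\ge Ls'^2+2c'^2$.

Second, $|s'|d_-=|cs'-sc'|\le1$. Hence $d_+^2\ge s'^2\theta^2$, and
\[
B_0d_+^2+2ER^2s'^2d_-^2\ge s'^2H(B_0\theta^2,2ER^2),\qquad
H(x,y):=\inf_{0<r\le1}\Big(\frac xr+yr\Big).
\]
Explicitly, $H(x,y)=x+y$ if $y\le x$, and $H(x,y)=2\sqrt{xy}$ otherwise.

Third, we replace $B$ by $B_0$ and $m$ by $m_0$ in \eqref{eq:end}. Note that $2\ell\theta\ge3.2\tau R^2$ and $16\tau-4\tau q_0-m_0-m\ge11\tau$. By \eqref{eq:B} and \eqref{eq:m}, the replacement leaves a surplus of at least
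\[
s'^2(\lambda-1)\tau\big(2\theta^2+0.73\cdot14.2R^2\big)\ge s'^2(\lambda-1)\tau(2+6R^2).
\]
Since $\lambda^2=1+\theta s'^2/(2-s'^2)$, we have $s'^2(\lambda-1)\ge0.41\theta(s'^2-2c'^2)$.

Together, these estimates show that \eqref{eq:end} is at least $c'^2G_0+s'^2G_1$, where
\begin{align*}
G_0={}&2g+2.6\tau^2-0.82\tau\theta(2+6R^2),\\
G_1={}&gL+\tau^2(5+2g+2R^2)+H(B_0\theta^2,2ER^2)+0.41\tau\theta(2+6R^2)\\
&+(1.6m_0+2E)R^2\theta-\frac{L\theta}{1+L}(4-q_0)-R^2(8\tau-2\tau q_0-m_0)^2.
\end{align*}
As $\theta(2+6R^2)\le8/3$, we get $G_0\ge\tau(1.8-3.4\tau)>0$.

For $G_1$, put $k=\tau/\theta\in[0.352,0.5]$, with $k(0)=1/2$. Divide by $\theta^2$, and use $J\ge2/W$, $k\ge0.352$ and $\mu\le\sqrt3$ in the positive terms. This gives
\begin{equation}\label{eq:G1}
\begin{aligned}
\frac{G_1}{\theta^2}\ge{}&\frac LW\Big(\frac1\theta+\frac1{(1+L)(1+R)}\Big)+H\Big(B_0,\frac{2ER^2}{\theta^2}\Big)+0.24g-1.1\\
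&-\frac2{(1+L)^2}-R^2\Big[k^2\Big(8-2q_0-\frac{6\tau}\mu\Big)^2-1.1-3.3\tau\Big].
\end{aligned}
\end{equation}
The square bracket is positive. On an interval $[\tau_1,\tau_2]$ we have $k\le\max\{k(\tau_1),k(\tau_2)\}$, because $E^2-2\kappa(1+3\tau+2\tau^3)$ is convex in $\tau$ for $0\le\kappa\le1/2$. By monotonicity, we obtain a lower bound for \eqref{eq:G1} on this interval as follows. Replace $k$ by that maximum, evaluate $W$, $1/\theta$ and $2ER^2/\theta^2$ at $\tau_2$, and evaluate everything else at $\tau_1$. With the same convention as before, the resulting numbers are at least those below.
\[
\begin{array}{c|cccccccc}
\tau_2&0.025&0.06&0.09&0.12&0.15&0.18&0.21&0.24\\
\text{bound}&0.66&0.87&0.78&0.27&0.11&0.07&0.05&0.03\\ \hline
\tau_2&0.26&0.28&0.3&0.315&0.33&0.345&0.355&\tau_0\\
\text{bound}&0.19&0.11&0.04&0.07&0.05&0.04&0.09&0.08
\end{array}
\]
Thus $G_1>0$, and Lemma~\ref{lem:alg} is proved. \qed

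\end{document}
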